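\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Sc}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Acirc}{\mathring{A}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\madm}{m_{\mathrm{ADM}}}
\newcommand{\dmu}{\,\mathrm d\mu}
\newcommand{\p}{\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Maximizers of the Hawking mass]{Surfaces of Willmore type that maximize the Hawking mass at every area}
\author{Claude}
\date{Autonomous unpublished manuscript}

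\begin{abstract}
We prove that the exterior region of an asymptotically flat three-manifold with nonnegative scalar curvature contains, for every area larger than that of its horizon, a smooth embedded surface which maximizes the Hawking mass among connected outward minimizing surfaces of this area around the horizon. The maximizers have positive mean curvature and solve the area-constrained Willmore equation. Their Hawking mass is monotone in the area, and they yield an exact formula for the ADM mass. No closeness to Schwarzschild is assumed. Large maximizers are almost umbilical spheres. Small ones are the leaves of the local foliation of Lamm, Metzger and Schulze if there is no horizon and the scalar curvature has a unique, non-degenerate maximum.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed surface in a Riemannian three-manifold $(M,g)$, with outward normal $\nu$, second fundamental form $A$ and mean curvature $H=\operatorname{tr}A$. Its Willmore energy and its Hawking mass are
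\[
\CW(\Sigma)=\int_\Sigma H^2\dmu,\qquad
m_H(\Sigma)=\sqrt{\frac{|\Sigma|}{16\pi}}\Big(1-\frac{\CW(\Sigma)}{16\pi}\Big).
\]
Once the area $|\Sigma|$ is fixed, maximizing $m_H$ is the same as minimizing $\CW$. The critical points of this problem are called surfaces of Willmore type. They satisfy
\begin{equation}\label{eq:main}
\Delta H+H|\Acirc|^2+H\Ric(\nu,\nu)+\lambda H=0
\end{equation}
for some $\lambda\in\bR$, where $\Acirc$ is the trace free part of $A$.

This equation is well understood in two perturbative regimes. For small area, minimizers exist in closed manifolds \cite{LM13,CL,MR} and concentrate at maxima of the scalar curvature $\Scal$ \cite{LM10,LM13,LauM}. Lamm, Metzger and Schulze \cite{LMS20} and Ikoma, Malchiodi and Mondino \cite{IMM} foliated a punctured neighborhood of any non-degenerate critical point of $\Scal$ by solutions. For large area, Lamm, Metzger and Schulze \cite{LMS11} foliated the ends of manifolds close to Schwarzschild by solutions, and observed that the Hawking mass is monotone along such a family if $\Scal\ge0$. Existence, uniqueness and local maximality of these large spheres were studied further in \cite{K,EK,EKMS}, always for metrics asymptotic to Schwarzschild.

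Much less is known outside these regimes. For arbitrary area, Mondino and Rivi\`ere \cite{MR} minimize in closed manifolds among bubble trees of possibly branched immersed spheres. In asymptotically flat manifolds Wei \cite{Wei} found maximizers of $m_H$ of small area. Eichmair and Koerber \cite[Section 1]{EK} point out that the existence of maximizers of general area is open. They also recall that the competitors have to be restricted in some way: spheres close to a horizon, joined by catenoidal necks, have arbitrarily large Hawking mass.

One would like to know whether the small and the large surfaces are the two ends of a single family, which has a member of every area and carries the Hawking mass from the horizon to infinity. We show that this is so. As competitors we take the connected outward minimizing surfaces, for which Huisken and Ilmanen \cite{HI} proved that the Hawking mass is a lower bound for the ADM mass $\madm$.

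We call a smooth, connected, complete three-manifold $(M,g)$ with compact, possibly empty boundary an \emph{exterior region} if the following hold.
\begin{enumerate}[(i)]
\item $(M,g)$ is asymptotically flat. That is, $\Scal$ is integrable, and the complement of a compact set is diffeomorphic to the complement of a ball in $\bR^3$, with $\p^k(g_{ij}-\delta_{ij})=O(|x|^{-\tau-k})$ for $k\le2$ and some $\tau>\frac12$.
\item $\p M$ is minimal, and every closed immersed minimal surface lies in $\p M$.
\end{enumerate}
Every asymptotically flat end lies in such a region \cite[Lemma 4.1]{HI}. We exclude Euclidean space throughout, since there the round spheres settle the problem. A surface is \emph{outward minimizing} if no surface enclosing it has less area. For $a>|\p M|$ let
\begin{equation}\label{eq:problem}
\mm(a)=\sup\big\{m_H(\Sigma)\ \big|\ \Sigma\text{ is outward minimizing and }|\Sigma|=a\big\},
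\end{equation}
where $\Sigma$ ranges over the smooth, closed, connected, embedded surfaces of any genus in the interior of $M$ that enclose $\p M$.

\begin{theorem}\label{thm:existence}
Let $(M,g)$ be an exterior region. Assume that $\Scal\ge0$ or that $\p M\neq\emptyset$. Then the supremum in \eqref{eq:problem} is attained for every $a>|\p M|$. Every maximizer has $H>0$, is strictly outward minimizing, and solves \eqref{eq:main} for some $\lambda\in\bR$.
\end{theorem}

We write $\Sigma_a$ for any maximizer of area $a$, and define its area radius $r$ by $a=4\pi r^2$. For a connected surface with $H>0$ let
\[
\CD(\Sigma)=8\pi\operatorname{genus}(\Sigma)+\int_\Sigma\big(2|\nabla\log H|^2+|\Acirc|^2+\Scal\big)\dmu .
\]

\begin{theorem}\label{thm:mass}
Let $(M,g)$ be an exterior region with $\Scal\ge0$. Then $\mm$ is locally Lipschitz and nondecreasing, $\mm(a)\to\madm$ as $a\to\infty$, and
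\begin{equation}\label{eq:derivative}
\frac{d\mm}{dr}=\frac{\CD(\Sigma_a)}{16\pi}\quad\text{for almost every }r.
\end{equation}
If $\p M$ is connected or empty and $|\p M|=4\pi r_0^2$, then
\begin{equation}\label{eq:massformula}
\madm=\sqrt{\frac{|\p M|}{16\pi}}+\frac1{16\pi}\int_{r_0}^\infty\CD(\Sigma_{4\pi r^2})\,dr .
\end{equation}
\end{theorem}

In the situation of \eqref{eq:massformula}, the maximizers are therefore spheres except for a set of radii of measure at most $2\madm$. The next two theorems describe the two ends of the family.

\begin{theorem}\label{thm:large}
Let $(M,g)$ be an exterior region with $\Scal\ge0$. Then $\CD(\Sigma_a)\to0$ as $a\to\infty$. In particular all maximizers of large area are spheres. Every compact subset of the interior of the support of $\Ric$ is enclosed by all maximizers of sufficiently large area. If no open set outside some compact set is flat, the same is true for every compact subset of $M$.
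\end{theorem}

\begin{theorem}\label{thm:small}
Let $(M,g)$ be an exterior region with $\Scal\ge0$ and $\p M=\emptyset$. Assume that $\Scal$ attains its maximum at a single point $p$ and that $\nabla^2\Scal(p)$ is non-degenerate. Then for small $a$ the maximizer is unique, and it is the leaf of area $a$ of the foliation around $p$ constructed in \cite{LMS20}.
\end{theorem}

Being outward minimizing is a nonlocal constraint which includes the inequality $H\ge0$. So it is not clear at first that a maximizer should be smooth or satisfy any equation. We deal with this by prescribing the least area needed to enclose $\Sigma$, in place of $|\Sigma|$. Passing to the least area enclosure does not increase the energy \cite{HI}. The enclosing area is differentiable at strictly outward minimizing surfaces, with the same derivative as the area. Hence the constraint leaves no trace in the Euler--Lagrange equation. It still gives compactness, because it forces blow-up limits to be planes or round spheres. We need neither a bound on the genus nor a small energy assumption.

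We proceed as follows. Section~\ref{sec:outward} treats the enclosing area and proves a compactness theorem under a bound for $\int H^4$. In Section~\ref{sec:equation} we add $\eps\int H^4$ to the energy and show that critical points are smooth. Section~\ref{sec:estimates} contains estimates that are uniform in $\eps$. Theorems~\ref{thm:existence} and~\ref{thm:mass} are proved in Section~\ref{sec:maximizers}, and Theorems~\ref{thm:large} and~\ref{thm:small} in Sections~\ref{sec:large} and~\ref{sec:small}.

\subsection*{Remarks}
We do not claim that the $\Sigma_a$ are unique or form a foliation in general, and we do not treat the problem without the outward minimizing condition. The bound $\mm\le\madm$ is taken from \cite{HI}, so \eqref{eq:massformula} refines the Penrose inequality and does not reprove it. The monotonicity of $\mm$ could also be deduced from the weak inverse mean curvature flow. What is new in Theorem~\ref{thm:mass} is the regularity of $\mm$ and the equality in \eqref{eq:derivative} and \eqref{eq:massformula}.

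Several ideas are borrowed. A positive solution $H$ of \eqref{eq:main} is used like a positive Jacobi field in \cite{LMS11,LM13}. Superquadratic approximations of curvature energies are studied in \cite{KLL}. The proof of \eqref{eq:derivative} combines Geroch's computation \cite{Ge} with Bray's way of differentiating a profile \cite{Bray}. For the isoperimetric problem, results analogous to Theorems~\ref{thm:existence} and~\ref{thm:large} are proved in \cite{CCE,CESY}.

\section{Outward minimizing surfaces}\label{sec:outward}

In this section we introduce the enclosing area and prove the compactness theorem. The sign of $\Scal$ plays no role before Section~\ref{sec:maximizers}.

An exterior region is diffeomorphic to $\bR^3$ with finitely many open balls with disjoint closures removed \cite[Lemma 4.1]{HI}. (The proof uses the asymptotics only to provide large strictly mean convex spheres.) We fill in these balls, denote the union of their closures by $E_0$, and extend both the metric and the chart at infinity smoothly. Thus $g$ is a metric on $\bR^3$ and $M=\bR^3\setminus\inte E_0$. With $\sigma=1+|x|$ we have
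\begin{equation}\label{eq:decay}
|g-\delta|+\sigma|\p g|+\sigma^2|\p^2g|\le C\sigma^{-\tau},
\end{equation}
and we may assume $\tau<1$. Balls $B_s(z)$ and $B_s=B_s(0)$ are Euclidean. Areas, perimeters $P$ and curvatures refer to $g$. We fix $s_0$ such that $E_0\subset B_{s_0}$ and $\p B_s$ is strictly mean convex for $s\ge s_0$.

A surface $\Sigma$ is \emph{admissible} if it is closed, connected and embedded, is locally the graph of a $W^{2,4}$ function, and bounds a compact domain $E$ with $E_0\subset\inte E$. The letter $E$ always denotes this domain. The \emph{enclosing area} of $\Sigma$ is
\begin{equation}\label{eq:alpha}
\alpha(\Sigma)=\inf\{P(F)\mid F\supset E\text{ bounded}\}.
\end{equation}

We recall some facts from \cite[Section 1]{HI}. The infimum is attained. Since $P(F\cup F')+P(F\cap F')\le P(F)+P(F')$, there is a largest minimizer $E^*$, called the hull of $E$, and $E\subset F$ implies $E^*\subset F^*$. The balls $B_s$ with $s\ge s_0$ are their own hulls. The surface $\Sigma$ is outward minimizing if $\alpha(\Sigma)=|\Sigma|$, and then $H\ge0$ almost everywhere. It is \emph{strictly} outward minimizing if $E^*=E$. If $\p E$ is smooth, then by \cite[Theorem 1.3 and (1.15)]{HI}
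\begin{equation}\label{eq:hull}
\begin{gathered}
\p E^*\text{ is of class }C^{1,1},\qquad H_{\p E^*}=0\text{ on }\p E^*\setminus\p E,\\
H_{\p E^*}=H_{\p E}\text{ almost everywhere on }\p E^*\cap\p E.
\end{gathered}
\end{equation}
In particular $\p E_0^*$ is minimal, so $E_0^*=E_0$ by (ii). Hence $\alpha(\Sigma)>|\p M|$ for all admissible $\Sigma$.

For a $C^1$ diffeomorphism $\Phi$ we have $\alpha(\Phi(\Sigma))=\inf_{F\supset E}P(\Phi(F))$. So $\alpha$ is continuous under $C^1$ convergence of embeddings. It also takes every value $a>|\p M|$. To see this, join surfaces parallel to the components of $\p M$ by thin tubes, or take a small sphere if $\p M=\emptyset$. This gives an admissible sphere of area less than $a$. Its exterior is diffeomorphic to $S^2\times[0,\infty)$, and the enclosing area of the slices is continuous and tends to infinity.

Comparing $E$ with $E\cup B_s(z)$, we see that an outward minimizing surface satisfies
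\begin{equation}\label{eq:growth}
|\Sigma\cap B_s(z)|\le Cs^2\quad\text{for all }z\in\bR^3\text{ and }s>0.
\end{equation}

The first lemma is a version of Danskin's envelope theorem \cite{Da}. We write $\Phi_X$ for the time one flow of a smooth, compactly supported vector field $X$.

\begin{lemma}\label{lem:envelope}
Let $\Sigma$ be admissible and strictly outward minimizing. As $X\to0$ in a finite dimensional space of vector fields,
\[
\alpha(\Phi_X(\Sigma))=|\Sigma|+\int_\Sigma\Div_\Sigma X\dmu+o(\|X\|).
\]
\end{lemma}

\begin{proof}
For every set $F$ of finite perimeter,
\[
P(\Phi_X(F))=P(F)+\int_{\p^*F}\Div_{\p^*F}X\dmu+O(\|X\|^2P(F)).
\]
The choice $F=E$ gives the upper bound. For the lower bound choose $F_X\supset E$ with $P(\Phi_X(F_X))=\alpha(\Phi_X(\Sigma))$. These sets lie in a fixed ball, and $P(F_X)\to P(E)$ as $X\to0$. Every $L^1$ limit of the $F_X$ is a minimizer in \eqref{eq:alpha} and hence equals $E$. By Reshetnyak's continuity theorem, the integral over $\p^*F_X$ differs from the one over $\Sigma$ by $o(\|X\|)$. Since $P(F_X)\ge P(E)$, the claim follows.
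\end{proof}

Next we adapt Simon's monotonicity identity \cite{Si} to our coordinates.

\begin{lemma}\label{lem:simon}
Let $\Sigma$ be admissible and outward minimizing, and let $z\in\Sigma$. Let $\chi$ be Lipschitz with $0\le\chi\le1$ and $\chi=1$ near $z$. Then
\begin{equation}\label{eq:simon}
16\pi\le\int_\Sigma\chi H^2\dmu+C\int_\Sigma\Big(\frac{|\nabla\chi|}{|x-z|}+\chi e_z\Big)\dmu,\qquad
e_z=\frac{|g(x)-g(z)|}{|x-z|^2}+\frac{|\p g(x)|}{|x-z|}.
\end{equation}
In particular, for $0<L\le\sigma(z)/4$,
\begin{equation}\label{eq:simonlocal}
\int_{\Sigma\cap B_{2L}(z)}H^2\dmu\ge16\pi-C\big(|\Sigma|L^{-2}+L\sigma(z)^{-1-\tau}\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ be the length of $x-z$ in the constant metric $g(z)$. Put $Y=(x-z)/d^2$ and $t=g(Y,\nu)$. A direct computation gives $\Div_\Sigma Y=2t^2+O(e_z)$. Apply the divergence theorem to $\chi Y$ on $\Sigma\cap\{d>\delta\}$. As $\delta\to0$ the boundary term tends to $-2\pi$. So $2\pi$ equals $\int\chi(Ht-2t^2)\dmu$ up to the error in \eqref{eq:simon}, and $Ht-2t^2\le H^2/8$.

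For \eqref{eq:simonlocal} let $\chi$ cut off between $B_L(z)$ and $B_{2L}(z)$. On the larger ball $e_z\le C\sigma(z)^{-1-\tau}|x-z|^{-1}$, and we integrate this using \eqref{eq:growth}.
\end{proof}

\begin{corollary}\label{cor:confine}
Let $a_0,w_0<\infty$, and assume $w_0<16\pi$ if $\p M=\emptyset$. Then the outward minimizing admissible surfaces with $|\Sigma|\le a_0$ and $\CW(\Sigma)\le w_0$ lie in a fixed compact set.
\end{corollary}

\begin{proof}
By \eqref{eq:simonlocal} the energy in $B_{\sigma(z)/4}(z)$ is at least $16\pi-o(1)$ as $z\in\Sigma$ tends to infinity. This settles the case $w_0<16\pi$. If $\p M\ne\emptyset$, choose $s\ge s_0$ with $|\p B_s|>a_0$. Then $\Sigma$ meets $\bar B_s$, for otherwise it would enclose this ball. If $\Sigma$ reached very far out, then by connectedness it would contain the centers of many disjoint balls of the above form. This contradicts $\CW(\Sigma)\le w_0$.
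\end{proof}

We will use the standard compactness theorem for surfaces with uniform local graph representations \cite{La,Bre}. Suppose that each point of $\Sigma_k$ is the center of a graph over a disc of fixed radius with a uniform $C^{1,\beta}$ bound, and fix base points in a bounded set. Then a subsequence converges to a complete connected immersion $\psi:S\to\bR^3$. This means that on each precompact subset of $S$ there are, for large $k$, embeddings $\psi_k$ into $\Sigma_k$ with $\psi_k\to\psi$ in $C^1$. If $S$ is compact and $\Sigma_k$ is connected, then $\psi_k$ is onto.

Blow-up limits will be identified as follows. Let $S$ be a complete connected $C^2$ surface immersed in Euclidean space with quadratic area growth, and assume that
\begin{equation}\label{eq:stable}
\int_S|\Acirc|^2f^2\dmu\le\int_S|\nabla f|^2\dmu\quad\text{for all }f\ge0\text{ with compact support}.
\end{equation}
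Logarithmic cut-off functions then show that $\Acirc=0$. So $S$ is a plane or a round sphere.

\begin{lemma}\label{lem:graphs}
Given a compact set and $C_0<\infty$, there are $\rho_0>0$ and $C<\infty$ with the following property. Let $\Sigma$ be an outward minimizing admissible surface in this set with $\int_\Sigma H^4\dmu\le C_0$. Then each point of $\Sigma$ is the center of a graph, over the disc of radius $\rho_0$ in its tangent plane, of a function with $W^{2,4}$ norm at most $C$.
\end{lemma}

\begin{proof}
For a graph $v$ with $|Dv|\le1$, a bound for $H$ in $L^4$ gives interior $W^{2,4}$ bounds. Indeed, the De Giorgi--Nash estimate for $Dv$ gives a H\"older bound, and then the Calder\'on--Zygmund estimate applies \cite[Theorems 8.24 and 9.11]{GT}.

Let $n$ be the Euclidean unit normal. Let $\rho(\Sigma)>0$ be the least intrinsic Euclidean distance between two points with $|n(x)-n(y)|\ge\frac1{10}$. Each point is the center of a graph of slope at most $1$ over a disc of radius $\rho(\Sigma)/2$. It therefore suffices to bound $\rho(\Sigma)$ from below.

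Suppose that $\rho_k=\rho(\Sigma_k)\to0$. Dilate by $\rho_k^{-1}$ around one of two points that realize $\rho_k$. A subsequence of the rescaled metrics converges to a constant metric, and the rescaled surfaces satisfy $\int H^4\dmu\le C_0\rho_k^2$. By the interior estimates, a subsequence converges to a complete minimal immersion $\psi:S\to\bR^3$. It has quadratic area growth by \eqref{eq:growth}. It is not a plane, because its normal is not constant.

Let $N$ be the outward unit normal of $\psi$, and let $f\ge0$ be smooth with compact support. For small $t>0$ and all large $k$, the map $(y,s)\mapsto\psi_k(y)+sN(y)$ is a local diffeomorphism near $\{y\in\operatorname{spt}f,\ 0\le s\le tf(y)\}$. Add the image of this set to $E_k$. Whether or not it crosses other sheets of $\Sigma_k$, the boundary of the union is contained in
\[
\big(\Sigma_k\setminus\psi_k(\{f>0\})\big)\cup(\psi_k+tfN)(\{f>0\}).
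\]
Since $\Sigma_k$ is outward minimizing, $\psi_k+tfN$ has at least the area of $\psi_k$ on $\{f>0\}$. Letting $k\to\infty$ and then $t\to0$, we obtain \eqref{eq:stable} from the second variation formula. So $S$ is a plane, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sheets}
Let $\Sigma_k$ be outward minimizing admissible surfaces which satisfy the conclusion of Lemma~\ref{lem:graphs} near a point $y$, uniformly in $k$. After passing to a subsequence, there is a small cylinder $Z$ centered at $y$ in which $\Sigma_k$ consists of $n\le2$ graphs over the base. They converge in $C^1$ to graphs which are tangent to the base at $y$. If $n=2$, then $E_k\cap Z$ is the layer between the two graphs.
\end{lemma}

\begin{proof}
By \eqref{eq:growth} only boundedly many sheets come close to $y$, and we may assume that they converge in $C^1$. We shrink the neighborhood to exclude those whose limit misses $y$. The other limits are tangent to each other at $y$, since a transverse intersection would persist for large $k$. So $\Sigma_k\cap Z$ consists of graphs $v_{1,k}<\dots<v_{n,k}$ whose limits are $O(|x'|^{3/2})$, and $E_k$ occupies every second layer.

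Suppose that the layer between $v_{i,k}$ and $v_{i+1,k}$ is not in $E_k$. Add its part over the disc of radius $\delta$ to $E_k$. This removes area at least $c\delta^2$ and creates lateral area at most $C\delta^{5/2}+o(1)$ as $k\to\infty$. For small $\delta$ this is impossible. So all inner layers belong to $E_k$, and the claim follows.
\end{proof}

For $\eps\ge0$ we set
\[
\CW_\eps(\Sigma)=\int_\Sigma(H^2+\eps H^4)\dmu .
\]

\begin{proposition}\label{prop:compact}
Let $\Sigma_k$ be outward minimizing admissible surfaces in a fixed compact set. Assume that $\int_{\Sigma_k}H^4\dmu\le C_0$ and $|\Sigma_k|\to b>|\p M|$. Then a subsequence converges in $C^1$ to an outward minimizing admissible surface $\Sigma$ of area $b$, and $\CW_\eps(\Sigma)\le\liminf\CW_\eps(\Sigma_k)$ for each $\eps\ge0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:graphs} and the area bound, a subsequence converges to an immersion $\psi:S\to M$ of a closed connected surface of area $b$. The local graphs converge weakly in $W^{2,4}$. Hence $H\ge0$ on $S$, and $\CW_\eps$ is lower semicontinuous. We have to show that $\psi$ is an embedding which avoids $\p M$.

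We use the strong maximum principle in the following form. Let $v_1\le v_2$ be $W^{2,4}$ graphs whose mean curvatures with respect to the upward normal satisfy $H_1\le0\le H_2$. Then $v_2-v_1$ is a nonnegative weak supersolution of a linear elliptic equation in divergence form with bounded coefficients. If the graphs touch, they coincide by the weak Harnack inequality \cite[Theorem 8.18]{GT}, and so they are minimal.

Suppose that $y\in\psi(S)\cap\p M$ and apply Lemma~\ref{lem:sheets}. Since $E_k\supset E_0$, the set $E_k\cap Z$ is not a thin layer. So $n=1$, and $E_k$ lies on the same side of this sheet as $E_0$. By the maximum principle the limit sheet lies in $\p M$. Thus $\psi^{-1}(\p M)$ is open and closed, and $\psi$ is injective on it. It must be empty, as otherwise $b\le|\p M|$.

Suppose next that $y$ has more than one preimage. By Lemma~\ref{lem:sheets} there are two sheets, and their outward normals point away from each other. By the maximum principle they coincide and are minimal. So the set of points of $S$ at which $\psi$ is not one-to-one is open, and it is closed because $\psi$ is an immersion. Hence $\psi$ is a closed minimal surface in the interior of $M$, contrary to (ii).

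Therefore $\Sigma=\psi(S)$ is admissible, and $\alpha(\Sigma)=\lim\alpha(\Sigma_k)=b=|\Sigma|$.
\end{proof}

\begin{corollary}\label{cor:hull}
If $\Sigma$ is admissible, then $\Sigma^*=\p E^*$ is admissible and strictly outward minimizing. Moreover $|\Sigma^*|=\alpha(\Sigma)$, and $\CW_\eps(\Sigma^*)\le\CW_\eps(\Sigma)$ for all $\eps\ge0$.
\end{corollary}

\begin{proof}
Assume first that $\Sigma$ is smooth. Then $E^*$ has no component disjoint from $E$, and its complement has no bounded component, since removing or filling one would lower the perimeter. In $\bR^3$ this implies that $\Sigma^*$ is connected. The rest follows from \eqref{eq:hull}.

In general, approximate $\Sigma$ in $W^{2,4}$ by smooth surfaces $\Sigma_j$ with $E_j\supset E$. The surfaces $\Sigma_j^*$ lie in a fixed ball, have $\int H^4\dmu$ bounded, and satisfy $|\Sigma_j^*|\to\alpha(\Sigma)>|\p M|$. Proposition~\ref{prop:compact} gives an admissible limit $\p\tilde E$ with area $\alpha(\Sigma)$ and $\CW_\eps(\p\tilde E)\le\CW_\eps(\Sigma)$. Since $E_j^*\supset E^*$, we have $\tilde E\supset E^*$. As $E^*$ is the largest minimizer, $\tilde E=E^*$.
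\end{proof}

\section{The equation}\label{sec:equation}

In this section we prove that critical points of $\CW_\eps$ under an area constraint are smooth. We write
\[
u=H+2\eps H^3,
\]
which is half the derivative of the integrand with respect to $H$.

Let $\delta\CW_\eps(X)$ be the derivative of $\CW_\eps(\Phi_{tX}(\Sigma))$ at $t=0$. It equals the derivative of $\CW_\eps(\Sigma)$ under the variation $h=\mathcal L_Xg$ of the metric. This variation changes $H$ by $O(|A||h|+|\nabla h|)$ and the area element by $O(|h|)$. Hence
\begin{equation}\label{eq:variation}
|\delta\CW_\eps(X)|\le C\int_\Sigma|u|\big(|A||h|+|\nabla h|\big)\dmu .
\end{equation}
If $\eps=0$, the energy is scale invariant, and we may replace $h$ by $\mathcal L_Xg-2g$.

\begin{proposition}\label{prop:regularity}
Let $\eps\ge0$ and $\lambda\in\bR$. Let $\Sigma$ be an outward minimizing admissible surface with
\begin{equation}\label{eq:weak}
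\delta\CW_\eps(X)=2\lambda\int_\Sigma\Div_\Sigma X\dmu\quad\text{for all }X.
\end{equation}
Then $\Sigma$ is smooth, $H>0$, and
\begin{equation}\label{eq:eps}
\Delta u+\big(|\Acirc|^2+\Ric(\nu,\nu)\big)u+\tfrac\eps2H^5+\lambda H=0 .
\end{equation}
\end{proposition}

For $\eps=0$ this is \eqref{eq:main}.

\begin{proof}
Write $\Sigma$ locally as the graph of $v\in W^{2,4}$. Then $H=-c^{ij}\p_{ij}v+b$ and $d\mu=J\,dx'$. Here $c^{ij}$, $b$ and $J>0$ are smooth functions of $(x',v,Dv)$, and $c^{ij}$ is positive definite. Variations $v+t\phi$ with $\phi\in C_c^\infty$ are induced by smooth ambient vector fields. So for $U=uJ$, equation \eqref{eq:weak} gives
\begin{equation}\label{eq:veryweak}
\int U\,c^{ij}\p_{ij}\phi\,dx'=\int(f^i\p_i\phi+f^0\phi)\,dx' .
\end{equation}
The components of $f$ are polynomials in $D^2v$ whose coefficients are smooth functions of $(x',v,Dv)$. Their degree is at most $4$, and at most $2$ if $\eps=0$. By density we may use any $\phi\in W^{2,4}$ with compact support. All function spaces below are local.

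We claim that, for $t\ge1$ and $1<q<\infty$,
\begin{equation}\label{eq:gain}
U,f\in L^t\quad\text{and}\quad\frac1q>\frac1t-\frac12\qquad\Longrightarrow\qquad U\in L^q .
\end{equation}
Let $\omega$ be smooth with compact support in a small disc. Solve $c^{ij}\p_{ij}\zeta=\omega$ on this disc with zero boundary values. The coefficients are H\"older continuous, so $\zeta$ is of class $C^2$, and
$\|\zeta\|_{W^{1,t'}}\le C\|\zeta\|_{W^{2,q'}}\le C\|\omega\|_{L^{q'}}$.
Inserting $\phi=\eta\zeta$ with a cut-off function $\eta$ yields $|\int\eta U\omega\,dx'|\le C\|\omega\|_{L^{q'}}$. This proves \eqref{eq:gain}.

By the Calder\'on--Zygmund theory, $H\in L^s$ with $4\le s<\infty$ implies $v\in W^{2,s}$. If $\eps=0$, we can take $t=2$ in \eqref{eq:gain} and get $v\in W^{2,s}$ for all $s<\infty$. If $\eps>0$, then $|H|^3\le C|U|$. So $v\in W^{2,s}$ improves to $v\in W^{2,3q}$ whenever $1/q>4/s-1/2$. This leads from $s=4$ to $s=5$, then to $s=9$, and then to all $s<\infty$.

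Now $c^{ij}\in W^{1,s}$ and $U,f\in L^s$ for all $s<\infty$. We rewrite \eqref{eq:veryweak} as
\[
\int U\,\p_j(c^{ij}\p_i\phi)\,dx'=\int(\tilde f^i\p_i\phi+f^0\phi)\,dx',\qquad\tilde f^i=f^i+U\p_jc^{ij}.
\]
We repeat the duality argument with the solution of $\p_j(c^{ij}\p_i\zeta)=\p_l\omega$. It lies in $W^{2,4}$ and satisfies $\|\zeta\|_{W^{1,s'}}\le C\|\omega\|_{L^{s'}}$. We obtain $U\in W^{1,s}$. Since $H$ is a smooth function of $u$, also $H\in W^{1,s}$, and so $v\in W^{3,s}$. Thus $U$ is a weak solution of $\p_i(c^{ij}\p_jU)=\p_i\tilde f^i-f^0$. If $v\in W^{k,s}$ for some $k\ge3$ and all $s$, this equation gives $U\in W^{k-1,s}$ and hence $v\in W^{k+1,s}$. So $\Sigma$ is smooth.

Under a variation with normal speed $\phi$, the mean curvature changes by $-\Delta\phi-(|A|^2+\Ric(\nu,\nu))\phi$. Using $|A|^2=|\Acirc|^2+\frac12H^2$, we obtain \eqref{eq:eps} from \eqref{eq:weak}. We can write it as
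\begin{equation}\label{eq:linear}
\Delta u+Vu=0,\qquad V=|\Acirc|^2+\Ric(\nu,\nu)+\frac{\frac\eps2H^4+\lambda}{1+2\eps H^2}.
\end{equation}
We know that $u\ge0$, and $\Sigma$ is not minimal by (ii). The strong maximum principle gives $u>0$.
\end{proof}

From now on a \emph{solution} is a surface as in Proposition~\ref{prop:regularity}, with $\eps\in[0,1]$. Dividing \eqref{eq:eps} by $H$ and integrating, we find
\begin{equation}\label{eq:divide}
\int_\Sigma\Big((1+6\eps H^2)|\nabla\log H|^2+(1+2\eps H^2)\big(|\Acirc|^2+\Ric(\nu,\nu)\big)+\tfrac\eps2H^4\Big)\dmu=-\lambda|\Sigma| .
\end{equation}
The Gauss equation for the Gauss curvature $K_\Sigma$ reads
\begin{equation}\label{eq:gauss}
\Ric(\nu,\nu)=\tfrac12\Scal-K_\Sigma+\tfrac14H^2-\tfrac12|\Acirc|^2 .
\end{equation}
For $\eps=0$, these two identities and the Gauss--Bonnet theorem give, as in \cite{LMS11},
\begin{equation}\label{eq:identity}
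\CD(\Sigma)=8\pi-\tfrac12\CW(\Sigma)-2\lambda|\Sigma| .
\end{equation}

\section{The estimates}\label{sec:estimates}

In this section we bound first the Lagrange parameter and then the curvature of solutions. Neither bound depends on $\eps$ or on the genus.

\begin{lemma}\label{lem:lambda}
Let $\Sigma_k$ be solutions in a fixed compact set, with parameters $\eps_k$ and $\lambda_k$. Assume that $\CW_{\eps_k}(\Sigma_k)\le C$ and $|\Sigma_k|\to b>|\p M|$. Then $\lambda_k$ is bounded.
\end{lemma}

\begin{proof}
It suffices to find a bounded subsequence of any given subsequence. We may assume that $\Sigma_k$ converges to a varifold $\mathcal V$ with compact support in $M$. We first show that $\mathcal V$ is not stationary in $(\bR^3,g)$.

Suppose it were. We argue as in the proof of \cite[Theorem 2.5]{Wh09}. Under the level set flow, a large ball $\bar B_s$ shrinks to a compact set $K_\infty$ whose boundary is a smooth closed minimal surface or empty \cite[Section 11]{Wh00}. By the avoidance principle, $K_\infty$ contains $E_0$ and the support of $\mathcal V$. Condition (ii) forces $K_\infty=E_0$, so $\mathcal V$ is supported in $\p M$. Let $N_\delta$ be the closed $\delta$-neighborhood of $E_0$. Then
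\[
|\Sigma_k|\le P(E_k\cup N_\delta)\le|\Sigma_k\setminus N_\delta|+|\p N_\delta|,
\]
and the first term on the right tends to zero. Letting $\delta\to0$, we get $b\le|\p M|$, a contradiction.

Hence there is a fixed vector field $X$ with $\int_{\Sigma_k}\Div_{\Sigma_k}X\dmu\ge1$ for large $k$. We drop the index $k$. From \eqref{eq:divide} and the bounds for area and energy we obtain
\[
\int_\Sigma(1+|A|^2)(1+\eps H^2)\dmu\le C(1+|\lambda|).
\]
Moreover $u^2\le4(H^2+\eps H^4)(1+\eps H^2)$. By \eqref{eq:weak}, \eqref{eq:variation} and the Cauchy--Schwarz inequality,
\[
|\lambda|\le C\int_\Sigma u(1+|A|)\dmu\le C\,\CW_\eps(\Sigma)^{1/2}(1+|\lambda|)^{1/2}.
\]
So $\lambda$ is bounded.
\end{proof}

The next lemma requires no bound on the energy, and the surfaces may leave every compact set.

\begin{lemma}\label{lem:blowup}
Let $\Sigma_k$ be solutions with $Q_k=\max_{\Sigma_k}|A|\to\infty$ and $\lambda_kQ_k^{-2}\to0$. After translating and dilating by $Q_k$, a subsequence converges in $C^2$ to a round sphere of the constant limit metric. In particular the areas tend to zero along this subsequence.
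\end{lemma}

\begin{proof}
Dilate around a point where $|A|=Q_k$. By \eqref{eq:decay}, a subsequence of the rescaled metrics converges in $C^2_{\mathrm{loc}}$ to a constant metric. The rescaled surfaces have $|A|\le1$, so they are locally graphs with uniform $C^{1,1}$ bounds.

For every $\eps\ge0$ we have $0\le\frac\eps2H^4/(1+2\eps H^2)\le\frac14H^2$. So the rescaled potential in \eqref{eq:linear} satisfies
\[
|\Acirc|^2-o(1)\le V\le|A|^2+o(1).
\]
The Harnack inequality and the interior $W^{2,q}$ estimates give $|\nabla\log u|\le C$ on the rescaled surfaces. Before rescaling,
\[
\nabla\log u=\frac{1+6\eps H^2}{1+2\eps H^2}\,\nabla\log H ,
\]
so $|\nabla\log H|\le|\nabla\log u|$, and this inequality is scale invariant. Hence the rescaled mean curvatures are uniformly Lipschitz. By the Schauder estimates the graphs are bounded in $C^{2,\beta}$.

A subsequence thus converges in $C^2_{\mathrm{loc}}$ to a complete connected immersed surface $S$. It has quadratic area growth by \eqref{eq:growth}, and $|A|=1$ at the base point. Since \eqref{eq:linear} has a positive solution, $\int Vf^2\dmu\le\int|\nabla f|^2\dmu$ for all $f$. In the limit this gives \eqref{eq:stable}. So $S$ is a round sphere. As $\Sigma_k$ is connected, all of it converges to $S$.
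\end{proof}

\begin{corollary}\label{cor:compact}
Under the assumptions of Lemma~\ref{lem:lambda}, a subsequence of $\Sigma_k$ converges in $C^1$ to an outward minimizing admissible surface $\Sigma$ of area $b$, and $\CW(\Sigma)\le\liminf\CW(\Sigma_k)$.
\end{corollary}

\begin{proof}
By Lemmas~\ref{lem:lambda} and~\ref{lem:blowup}, $|A|$ is uniformly bounded. So Proposition~\ref{prop:compact} applies.
\end{proof}

\section{The maximizers}\label{sec:maximizers}

In this section we prove Theorems~\ref{thm:existence} and~\ref{thm:mass}. For $a>|\p M|$ let
\[
w(a)=\inf\{\CW(\Sigma)\mid\Sigma\text{ admissible},\ \alpha(\Sigma)=a\}<\infty .
\]
Let $I=(|\p M|,\infty)$ if $\p M\ne\emptyset$, and let $I=\{a>0\mid w(a)<16\pi\}$ otherwise.

\begin{proposition}\label{prop:minimizer}
For $a\in I$ the infimum $w(a)$ is attained. Every minimizer is smooth and strictly outward minimizing, has area $a$ and $H>0$, and solves \eqref{eq:main}.
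\end{proposition}

\begin{proof}
Fix $w_0>w(a)$, with $w_0<16\pi$ if $\p M=\emptyset$. For $\eps>0$ consider the functional
\[
\CJ_\eps(\Sigma)=\CW_\eps(\Sigma)+\eps^{-1}(\alpha(\Sigma)-a)^2
\]
on admissible surfaces. Testing with surfaces of enclosing area $a$ shows that
\begin{equation}\label{eq:limsup}
\limsup_{\eps\to0}\,\inf\CJ_\eps\le w(a).
\end{equation}

Fix $\eps$ so small that $\inf\CJ_\eps<w_0$ and $a-\sqrt{\eps w_0}>|\p M|$. By Corollary~\ref{cor:hull}, there is a minimizing sequence of outward minimizing surfaces with $\CJ_\eps<w_0$. Their areas differ from $a$ by at most $\sqrt{\eps w_0}$, and $\int H^4\dmu\le w_0/\eps$. By Corollary~\ref{cor:confine} they lie in a compact set which does not depend on $\eps$. Proposition~\ref{prop:compact} yields a minimizer $\Sigma^\eps$ of $\CJ_\eps$. Replacing it by its hull, we may assume that it is strictly outward minimizing.

Small deformations of $\Sigma^\eps$ are admissible. So Lemma~\ref{lem:envelope} shows that $\Sigma^\eps$ satisfies \eqref{eq:weak} with $\lambda=(a-|\Sigma^\eps|)/\eps$. Hence it is a solution. As $\eps\to0$ we have $|\Sigma^\eps|\to a$ and $\CW_\eps(\Sigma^\eps)\le w_0$. By Corollary~\ref{cor:compact} and \eqref{eq:limsup}, a subsequence converges to an admissible surface with $\alpha=a$ and $\CW\le w(a)$. This is a minimizer.

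Now let $\Sigma$ be any minimizer. By Corollary~\ref{cor:hull}, $\Sigma^*$ is also one. Since $\Sigma^*$ is not minimal, there is a vector field $Y$ with $\int_{\Sigma^*}\Div_{\Sigma^*}Y\dmu=1$. Let $X$ satisfy $\int_{\Sigma^*}\Div_{\Sigma^*}X\dmu=0$. By Lemma~\ref{lem:envelope},
\[
\alpha(\Phi_{tX+sY}(\Sigma^*))=a+s+o(|s|+|t|).
\]
The left hand side is continuous in $(s,t)$. So it equals $a$ for some $s=s(t)=o(t)$, and minimality gives $\delta\CW(X)=0$. This proves \eqref{eq:weak} with $\eps=0$ and $2\lambda=\delta\CW(Y)$. By Proposition~\ref{prop:regularity}, $\Sigma^*$ is smooth, has $H>0$ and solves \eqref{eq:main}. Away from $\Sigma$ the hull is locally area minimizing, so $H>0$ forces $\Sigma^*\subset\Sigma$. As $\Sigma$ is connected, $\Sigma=\Sigma^*$.
\end{proof}

It follows that for $a\in I$ the maximizers in \eqref{eq:problem} are exactly these minimizers, and
\begin{equation}\label{eq:mw}
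\mm(a)=\frac r2\Big(1-\frac{w(a)}{16\pi}\Big).
\end{equation}

\begin{proposition}\label{prop:profile}
The set $I$ is open and $w$ is locally Lipschitz on $I$. At each point of $I$ where $w$ is differentiable, \eqref{eq:derivative} holds for every maximizer.
\end{proposition}

\begin{proof}
Let $\Sigma$ be a minimizer for $a\in I$ with parameter $\lambda$, and let $Y$ be as in the preceding proof. The surfaces $\Phi_{sY}(\Sigma)$ have enclosing area $a+s+o(s)$ and energy $w(a)+2\lambda s+o(s)$. Therefore
\begin{equation}\label{eq:support}
w(a')\le w(a)+2\lambda(a'-a)+o(|a'-a|)\quad\text{as }a'\to a .
\end{equation}
So $I$ is open and $w$ is upper semicontinuous on $I$.

On a compact interval in $I$ we thus have $w\le w_0$, where $w_0<16\pi$ if $\p M=\emptyset$. The corresponding minimizers lie in a compact set by Corollary~\ref{cor:confine}. Their parameters are bounded by Lemma~\ref{lem:lambda}, and $w$ is lower semicontinuous by Corollary~\ref{cor:compact}. A continuous function that satisfies \eqref{eq:support} at every point, with $\lambda$ bounded, is Lipschitz.

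Where $w$ is differentiable, \eqref{eq:support} gives $w'(a)=2\lambda$. By \eqref{eq:mw} and \eqref{eq:identity},
\[
16\pi\frac{d\mm}{dr}=8\pi-\tfrac12w(a)-2\lambda a=\CD(\Sigma).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
It remains to show that $I=(0,\infty)$ if $\p M=\emptyset$ and $\Scal\ge0$. The metric is not flat, since we have excluded Euclidean space. Mondino and Templeton-Browne \cite{MTB} construct, around any point, perturbed geodesic spheres of small radius $\rho$ with
\[
m_H=\tfrac1{12}\Scal\rho^3+\Big(\tfrac1{120}\Delta\Scal+\tfrac1{90}\big|\Ric-\tfrac13\Scal g\big|^2-\tfrac1{144}\Scal^2\Big)\rho^5+O(\rho^6).
\]
We take a point where $\Scal>0$ or, if $\Scal\equiv0$, a point where $\Ric\ne0$. Then these spheres have $\CW<16\pi$. So $I$ contains arbitrarily small numbers.

Suppose that a component of $I$ has a finite right endpoint $a_1$. Since $\CD\ge0$, the positive function $\mm$ is nondecreasing on this component. By \eqref{eq:mw} there is $w_0<16\pi$ with $w(a)\le w_0$ for $a$ slightly below $a_1$. By Corollaries~\ref{cor:confine} and~\ref{cor:compact}, a sequence of minimizers with $a\nearrow a_1$ converges to an admissible surface with $\alpha=a_1$ and $\CW\le w_0$. So $a_1\in I$, which is impossible because $I$ is open.
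\end{proof}

To identify the limit of $\mm$ we use the main estimate of \cite{HI} in the following form.

\begin{theorem}[Huisken--Ilmanen]\label{thm:HI}
Let $\tilde g$ be a metric on $\bR^3$ which satisfies \textup{(i)}. Let $\Sigma$ be a smooth, closed, connected, embedded surface, outside of which $\tilde g$ has nonnegative scalar curvature. Then, with all quantities taken with respect to $\tilde g$,
\[
\sqrt{\frac{\alpha(\Sigma)}{16\pi}}\Big(1-\frac{\CW(\Sigma)}{16\pi}\Big)\le\madm .
\]
\end{theorem}

Indeed, the left hand side is at most the Hawking mass of the boundary of the hull. The weak inverse mean curvature flow starting there stays connected \cite[Lemma 4.2]{HI}. Its Hawking mass is nondecreasing \cite[Formula 5.8]{HI}, with limit at most $\madm$ \cite[Lemma 7.4]{HI}. The last step assumes decay of order one. The general case follows from the density theorem of Schoen and Yau \cite{SY81}, because both sides converge under that approximation. See also \cite{BFM}.

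\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Proposition~\ref{prop:profile} gives the Lipschitz property and \eqref{eq:derivative}, and hence the monotonicity. By Theorem~\ref{thm:HI}, $\mm\le\madm$. The spheres $\p B_s$ with $s\ge s_0$ are competitors in \eqref{eq:problem}. Their Hawking mass tends to $\madm$, by \eqref{eq:gauss} and the formula for the mass in terms of the Einstein tensor \cite{MT}. So $\mm(a)\to\madm$.

If $\p M=\emptyset$, then $0<\mm(a)\le r/2$, so $\mm(a)\to0$ as $a\to0$. If $\p M$ is connected, consider the surfaces at small distance $t$ from $\p M$. They are admissible, and as $t\to0$ their energy tends to zero and their enclosing area tends to $|\p M|$. Hence $w(a)\to0$ and $\mm(a)\to r_0/2$ as $a\searrow|\p M|$. In both cases \eqref{eq:massformula} follows by integrating \eqref{eq:derivative}.
\end{proof}

\section{Large area}\label{sec:large}

In this section we prove Theorem~\ref{thm:large}. Let $\Sigma=\Sigma_a$ be any maximizer and let $a\to\infty$. Since $\mm(a)$ converges, $\CW(\Sigma)\to16\pi$. From \eqref{eq:identity} and $\Scal\ge0$ we get
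\begin{equation}\label{eq:A2}
\int_\Sigma|A|^2\dmu\le C+2|\lambda|a .
\end{equation}
By \eqref{eq:growth},
\begin{equation}\label{eq:weights}
\int_\Sigma\sigma^{-\beta}\dmu\le Cr^{2-\beta}\quad(0<\beta<2),\qquad
\int_{\Sigma\setminus B_s}\sigma^{-2-2\tau}\dmu\le C(1+s)^{-2\tau}\quad(s\ge0).
\end{equation}

\begin{lemma}\label{lem:largelambda}
As $a\to\infty$ we have $\lambda a\to0$ and $\CD(\Sigma_a)\to0$.
\end{lemma}

\begin{proof}
We first show that no energy stays in a fixed ball $B_s$. By \eqref{eq:growth} there is $z\in\Sigma$ with $|z|\ge cr$. Apply \eqref{eq:simon} with a function $\chi$ that vanishes on $B_s$ and equals one outside $B_{2s}$. The term with $\nabla\chi$ is $O(s/r)$. The integral of $e_z$ over $\Sigma\cap B_{\sigma(z)/2}(z)$ is $O(r^{-\tau})$, as in Lemma~\ref{lem:simon}. Outside this ball
\[
e_z\le C(\sigma^{-\tau}+r^{-\tau})r^{-2}+C\sigma^{-1-\tau}r^{-1},
\]
which also integrates to $O(r^{-\tau})$ by \eqref{eq:weights}. So the energy outside $B_s$ is at least $16\pi-o(1)$, and therefore $\int_{\Sigma\cap B_s}H^2\dmu\to0$.

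Now let $X$ agree with the position vector field near $\Sigma$. By \eqref{eq:decay}, the tensor $h=\mathcal L_Xg-2g$ satisfies $|h|+\sigma|\nabla h|\le C\sigma^{-\tau}$. Hence $\int_\Sigma\Div_\Sigma X\dmu=2a+O(r^{2-\tau})$. We use \eqref{eq:weak} and \eqref{eq:variation} and split the integral at $\p B_s$:
\[
|\lambda|a\le C\int_\Sigma H\big(|A|\sigma^{-\tau}+\sigma^{-1-\tau}\big)\dmu
\le C\big(\|H\|_{L^2(\Sigma\cap B_s)}+s^{-\tau}\big)\big(1+\|A\|_{L^2(\Sigma)}\big).
\]
Since $s$ is arbitrary, \eqref{eq:A2} gives $|\lambda|a\le o(1)(1+|\lambda|a)^{1/2}$. So $\lambda a\to0$, and $\CD(\Sigma_a)\to0$ by \eqref{eq:identity}.
\end{proof}

Since $\CD\ge8\pi\operatorname{genus}$, large maximizers are spheres. To locate them we use a deformation of the metric modelled on the rigidity argument of Schoen and Yau \cite{SY79}.

\begin{lemma}\label{lem:flat}
Let $\Sigma_k$ be maximizers with areas $a_k\to\infty$. Let $B$ be a ball whose closure is disjoint from all the $E_k$. Then $\Ric=0$ on $B$.
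\end{lemma}

\begin{proof}
Suppose not. Choose $\eta\in C_c^\infty(B)$ with $\eta\ge0$ and $c_0=\int\eta|\Ric|^2\,dv_g>0$. Put $g_t=g-t\eta\Ric$ for small $t>0$. The function $q=\Scal(g_t)-\Scal(g)$ is supported in $B$. By the first variation of the scalar curvature,
\[
|q|\le Ct,\qquad\int q\,dv_{g_t}=c_0t+O(t^2).
\]

Let $N_k=\bR^3\setminus\inte E_k$. For a bounded set $U\subset N_k$, comparing $E_k$ with $E_k\cup U$ shows that $|\p U\cap\Sigma_k|\le|\p U\setminus\Sigma_k|$. With the isoperimetric inequality of $(\bR^3,g)$ and the coarea formula, this gives
\[
\|f\|_{L^6(N_k)}\le C\|\nabla f\|_{L^2(N_k)}
\]
for all $f$ with bounded support. No boundary condition on $\Sigma_k$ is needed, and $C$ does not depend on $k$.

For small $t$, the Lax--Milgram theorem therefore yields a solution $\phi_k$ of
\[
8\Delta_{g_t}\phi_k=q\phi_k\ \text{ in }N_k,\qquad\p_\nu\phi_k=0\ \text{ on }\Sigma_k,\qquad\|\phi_k-1\|_{L^6(N_k)}\le Ct .
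\]
Moser iteration on $N_k\cap B_{\sigma(x)/2}(x)$ uses only this Sobolev inequality and the weak form of the Neumann problem. It gives
\begin{equation}\label{eq:phi}
|\phi_k-1|\le Ct\sigma^{-1/2},
\end{equation}
again uniformly in $k$. Near infinity $\phi_k$ is harmonic. With the barrier $|x|^{-\tau}$ and the Schauder estimates we see that $\tilde g_k=\phi_k^4g_t$, extended smoothly across $\Sigma_k$, satisfies (i). Its scalar curvature on $N_k$ is $\phi_k^{-4}\Scal(g)\ge0$. Since there is no flux through $\Sigma_k$,
\[
\madm(\tilde g_k)=\madm(g)-\frac1{16\pi}\int q\phi_k\,dv_{g_t}=\madm(g)-\frac{c_0t}{16\pi}+O(t^2).
\]
We fix $t$ so small that the right hand side is at most $\madm(g)-c_0t/32\pi$ for all $k$.

By the Neumann condition, $\Sigma_k$ has the same Willmore energy for $\tilde g_k$ as for $g$. Its enclosing area for $\tilde g_k$ is $(1+o(1))a_k$. Indeed, the upper bound follows from \eqref{eq:phi} and \eqref{eq:weights}. For the lower bound let $F\supset E_k$ be bounded and let $s$ be large. Then
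\[
P_{\tilde g_k}(F)\ge(1-Cs^{-1/2})\big(P(F\cup B_s)-Cs^2\big)\ge(1-Cs^{-1/2})(a_k-Cs^2).
\]
Theorem~\ref{thm:HI} now gives $\madm(\tilde g_k)\ge(1+o(1))\,\mm(a_k)\to\madm(g)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Only the statements about enclosed sets remain. Let $\Omega$ be the interior of the support of $\Ric$ in $M\setminus\p M$. Suppose that there are maximizers $\Sigma_k$ with $a_k\to\infty$ and points $y_k\notin\inte E_k$ with $y_k\to y\in\Omega$.

By Lemmas~\ref{lem:largelambda} and~\ref{lem:blowup}, $|A|$ is uniformly bounded on $\Sigma_k$. So Lemma~\ref{lem:sheets} applies at $y$, with $Z\subset\Omega$. If $n=0$, then $Z$ is disjoint from $E_k$ for large $k$, because it contains $y_k$. If $n=1$ or $n=2$, then along a subsequence the top or the bottom layer of $Z$ lies outside $E_k$. In all cases a fixed closed ball in $\Omega$ is disjoint from infinitely many $E_k$. This contradicts Lemma~\ref{lem:flat}.

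Finally, if no open set near infinity is flat, then $\p B_s\subset\Omega$ for all large $s$. The complement of $E_k$ is connected and unbounded. So $\p B_s\subset\inte E_k$ implies $B_s\subset E_k$.
\end{proof}

\section{Small area}\label{sec:small}

In this section we prove Theorem~\ref{thm:small}. We show that small maximizers lie in the range of the local uniqueness theorem of \cite{LMS20}. The first part of the argument is close to \cite{LM10,LM13}.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Note that $\Scal(p)>0$. Small geodesic spheres $S_\rho(p)$ satisfy
\[
\CW(S_\rho(p))=16\pi-\big(\tfrac23\Scal(p)+o(1)\big)|S_\rho(p)| .
\]
Their enclosing area is at most $|S_\rho(p)|$ and takes all small positive values. Hence
\begin{equation}\label{eq:smallupper}
w(a)\le16\pi-\big(\tfrac23\Scal(p)-o(1)\big)a\quad\text{as }a\to0 .
\end{equation}

Let $\Sigma=\Sigma_a$ be any maximizer, let $z\in\Sigma$, and let $a\to0$. Apply \eqref{eq:simonlocal} with $L$ a large fixed multiple of $r$. It shows that each ball of radius $2L$ centered on $\Sigma$ carries energy more than $8\pi$. Since $\CW(\Sigma)<16\pi$, the diameter of $\Sigma$ is $O(r)$.

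For $X=x-z$, the tensor $h=\mathcal L_Xg-2g$ satisfies $|h|\le Cr$ and $|\nabla h|\le C$ on $\Sigma$. So \eqref{eq:weak} and \eqref{eq:variation} give $|\lambda|a\le Cr(1+\|A\|_{L^2(\Sigma)})$. Together with \eqref{eq:A2}, which holds for all maximizers, this shows that $\lambda a\to0$. Moreover $a\max|A|^2\ge\frac12\CW(\Sigma)\ge4\pi$. By Lemma~\ref{lem:blowup}, the rescaled surfaces approach round spheres in $C^2$.

Integrating \eqref{eq:gauss}, we now find
\[
\CW(\Sigma)\ge16\pi+\int_\Sigma\big(4\Ric(\nu,\nu)-2\Scal\big)\dmu=16\pi-\big(\tfrac23\Scal(z)+o(1)\big)a .
\]
Comparing with \eqref{eq:smallupper}, we get $\Scal(z)\to\Scal(p)$. Since $\Scal$ tends to zero at infinity, $z\to p$. By \eqref{eq:main} and the Schauder estimates, the convergence of the rescaled surfaces is smooth.

Hence $\Sigma$ is the radial graph of a function $\rho(1+v)$ in normal coordinates around a point $\exp_p\xi$. Here $\rho\to0$, $\xi\to0$, and $v\to0$ in $C^{4,1/2}(S^2)$. By the implicit function theorem we may choose $\rho$ and $\xi$ so that $v$ is orthogonal to the kernel $\mathcal K$ of $\Delta(\Delta+2)$, which is spanned by $1,x^1,x^2,x^3$. We rescale \eqref{eq:main} to the unit sphere and use the expansion for geodesic spheres in \cite[Proposition 2.1]{LMS20}. This gives, in $C^{0,1/2}(S^2)$,
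\[
\Delta(\Delta+2)v-2\rho^2\lambda=\rho^2\big(4\Ric_p(x,x)-\tfrac23\Scal(p)\big)+o\big(\rho^2+\rho^2|\lambda|+\|v\|_{C^{4,1/2}}\big).
\]
Projecting onto the constants and onto $\mathcal K^\perp$, we first obtain $\rho^2|\lambda|+\|v\|_{C^{4,1/2}}\le C\rho^2$. It then follows that
\[
\lambda\to-\tfrac13\Scal(p)\qquad\text{and}\qquad\rho^{-2}v\to\varphi_0\ \text{ in }C^{4,1/2}(S^2),
\]
where $\varphi_0\in\mathcal K^\perp$ solves $\Delta(\Delta+2)\varphi_0=4\Ric_p(x,x)-\frac43\Scal(p)$.

By \cite[Corollary 5.1]{LMS20}, a solution of \eqref{eq:main} of this form is the leaf of the same area, provided that $(\rho,\xi,\rho^{-2}v,\lambda)$ is close enough to $(0,0,\varphi_0,-\frac13\Scal(p))$. Here $\lambda$ has the sign used in \cite[Section 3]{LMS20}, which agrees with \eqref{eq:main}. So every maximizer of sufficiently small area is this leaf.
\end{proof}

\end{document}
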